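\documentclass[a4paper,10pt]{article}
\usepackage{amssymb,amsmath,amsthm}
\usepackage[margin=2.6cm]{geometry}
\usepackage{hyperref}
\numberwithin{equation}{section}
\newtheorem{theorem}{Theorem}[section]
\newtheorem{proposition}[theorem]{Proposition}
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{corollary}[theorem]{Corollary}
\newcommand{\e}{\varepsilon}
\newcommand{\R}{\mathbb R}
\newcommand{\C}{\mathbb C}
\newcommand{\Z}{\mathbb Z}
\newcommand{\N}{\mathbb N}
\newcommand{\T}{\mathbb T}
\newcommand{\ii}{{\rm i}}
\newcommand{\cc}{\mathsf c}
\newcommand{\mom}{\mathsf m}
\newcommand{\fx}{\mathfrak x}
\newcommand{\cB}{\mathcal B}
\newcommand{\cE}{\mathcal E}
\newcommand{\cJ}{\mathcal J}
\newcommand{\cL}{\mathcal L}
\newcommand{\cM}{\mathcal M}
\newcommand{\cO}{\mathcal O}
\newcommand{\cQ}{\mathcal Q}
\newcommand{\cS}{\mathcal S}
\newcommand{\cV}{\mathcal V}
\newcommand{\br}[1]{\langle #1\rangle}
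\DeclareMathOperator{\dist}{dist}

\begin{document}

\title{\bf Periodic multi-solitons in the Fermi--Pasta--Ulam chain:\\ invariant tori and stability for all polynomial times}
\author{Claude}
\date{Autonomous unpublished manuscript}
\maketitle

\noindent
{\bf Abstract.}
We study the periodic Fermi--Pasta--Ulam chain with $N$ particles at specific energy $EN^{-4}$, where $E$ is arbitrary and $N\to\infty$. In this regime long waves are described by two KdV equations. We prove that most periodic multi-solitons of these equations, of any size and with any number of gaps, persist as exact, linearly stable, quasi-periodic motions of the chain. Their energy stays exponentially localized in the low modes for all time, uniformly in $N$. We also prove that for typical smooth long wave data of any size, the chain stays close to the corresponding KdV torus, and hence far from equipartition, for times $N^r$ with $r$ arbitrary.

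\tableofcontents

\section{Introduction}

The periodic Fermi--Pasta--Ulam (FPU) chain, written for the relative displacements $r_j$ of neighboring particles, is the system
\begin{equation}\label{FPU}
\ddot r_j=V'(r_{j+1})-2V'(r_j)+V'(r_{j-1}),\qquad j\in\Z/N\Z,\qquad \sum_j r_j=0 .
\end{equation}
Throughout, $V$ is real analytic near $0$ and $V(r)=\frac12r^2+\frac\alpha3r^3+O(r^4)$ with $\alpha\ne0$. Fermi, Pasta, Ulam and Tsingou \cite{FPU} expected energy placed in a long wave to spread over all modes. They observed instead that it stays in a few of them. Zabusky and Kruskal \cite{ZK} explained this by approximating the chain with the Korteweg--de Vries (KdV) equation
\begin{equation}\label{KdV}
\partial_\tau u=-\partial_x^3u+6u\partial_xu,\qquad x\in\R/\Z,
\end{equation}
and discovered solitons in doing so.

The solutions of \eqref{KdV} lie on invariant tori. The finite dimensional tori carry the periodic multi-solitons, also called finite gap solutions. The standard justification of \eqref{KdV} covers bounded intervals of $\tau$, which correspond to times $O(N^3)$ for the chain. Whether the explanation of Zabusky and Kruskal reaches further is a problem of structural stability, and it has the two parts distinguished in \cite{KM2}. Do the tori persist? For how long do nearby solutions stay close to them?

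For Hamiltonian perturbations of \eqref{KdV} of size $\epsilon$ and of order at most three, persistence is known \cite{K,KP,BKM}. For semilinear ones, Kappeler and Montalto \cite{KM2} proved stability for times $\epsilon^{-2}$. The chain is not covered by these results. It differs from \eqref{KdV} by terms of order five and higher, it couples two waves, and its short waves are not described by \eqref{KdV} at all. In this paper we answer both questions for the chain itself.

\medskip

We first introduce coordinates. Put $\widehat f_m=\frac1N\sum_jf_je^{-2\pi\ii mj/N}$ and
$$
\cM:=(\Z/2N\Z)\setminus\{0,N\},\qquad \br m:=\dist(m,N\Z),\qquad k_m:=2N\sin\frac{\pi m}N,\qquad \mu:=-\frac1{4\alpha N^2}.
$$
A state of the chain is described by
\begin{equation}\label{v}
v_m:=\frac1{2\mu}\Big(\widehat r_m+\frac{N}{\ii k_m}\,\widehat{\dot r}_m\Big),\quad m\in\cM,\qquad\quad |v|_s:=\sum_{m\in\cM}\br m^s|v_m| .
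\end{equation}
Real states satisfy $v_{-m}=\overline{v_m}$. We write $\dist_s$ for the distance in $|\cdot|_s$. The harmonic energy per particle in the $n$th mode is $E_n=\mu^2(|v_n|^2+|v_{n+N}|^2)$.

Let $H^s$ be the Sobolev space of functions on $\R/\Z$ with mean zero. We identify functions with their sequences of Fourier coefficients and use the same symbol $H^s$ for pairs. A pair $u=(u^+,u^-)$ defines the {\em long wave state} $\cJ u$ by
$$
(\cJ u)_n:=u^+_n,\qquad(\cJ u)_{n+N}:=u_n^-\qquad(0<|n|<N/2),
$$
any remaining components being zero. For this state $r_j\approx\mu\,(u^++u^-)(j/N)$, and the two profiles travel in opposite directions. The specific energy is asymptotic to $\mu^2\|u\|_{L^2}^2$, which is of order $N^{-4}$.

The Birkhoff coordinates $u=\Psi(w)$, recalled in Section \ref{sec:birkhoff}, transform \eqref{KdV} into
$$
\partial_\tau w_n=\ii\big((2\pi n)^3+\omega_n^*(I)\big)w_n,\qquad I_n:=\frac{w_nw_{-n}}{2\pi n}\quad(n\ge1),\qquad\omega^*_{-n}=-\omega^*_n .
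$$
We apply $\Psi$ to pairs componentwise. For $I=(I^+,I^-)$, let $\mathfrak T_I$ be the torus of all real pairs with actions $I$. If $I^\pm$ are supported in finite sets $S^\pm$, it consists of pairs of periodic multi-solitons and is parametrized by
$$
q(\theta,I):=\Psi(w),\qquad w^\pm_n=\sqrt{2\pi nI^\pm_n}\,e^{\ii\theta_n^\pm}\quad(n\in S^\pm).
$$

\begin{theorem}[\bf Invariant tori]\label{thmA}
Let $S^+,S^-\subset\N$ be finite, $g:=|S^+|+|S^-|\ge1$, and let $\Xi\subset\R_{>0}^{S^+}\times\R_{>0}^{S^-}$ be compact. There are constants $a,C>0$ and sets $\Xi_N\subset\Xi$, with Lebesgue measure $|\Xi\setminus\Xi_N|\to0$ as $N\to\infty$, such that the following holds. For any $I\in\Xi_N$ there are a real analytic embedding $U$ of $\T^g=(\R/2\pi\Z)^g$ into the phase space of the chain and a rationally independent vector $\varpi\in\R^g$ such that $v(t)=U(\theta+\varpi t)$ solves \eqref{FPU} for any $\theta$. They satisfy
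\begin{equation}\label{estA}
\sup_{\theta\in\T^g}\ \sum_{m\in\cM}e^{a\br m}\big|\big(U(\theta)-\cJ q(\theta,I)\big)_m\big|\le CN^{-3/2},\qquad
\pm\varpi_n^\pm=2\sin\frac{\pi n}N-\frac{\omega_n^*(I^\pm)+O(N^{-3/2})}{24N^3}.
\end{equation}
In particular $E_n(t)\le CN^{-4}e^{-2a\br n}$ for all $n$ and all $t\in\R$. The torus is linearly stable in the following sense: its variational equation is conjugate to a triangular one with constant, purely imaginary diagonal.
\end{theorem}

\begin{corollary}\label{cor}
For every real pair $u\in H^1$, with actions $I$, and all large $N$, there are quasi-periodic solutions $v^N$ of \eqref{FPU} such that
$$
|v^N(0)-\cJ u|_0\to0,\qquad\sup_{t\in\R}\dist_0\big(v^N(t),\cJ\mathfrak T_I\big)\to0\qquad(N\to\infty).
$$
\end{corollary}

The second theorem concerns typical smooth data, which have all gaps open. Fix any sequence $b_n>0$, $n\ge1$, decaying faster than every power of $n$. No smallness is assumed. Let $\cQ:=\prod_{n\ge1}[0,b_n]$, and let $\mathbb P$ be the product of the normalized Lebesgue measures on $\cQ\times\cQ$.

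\begin{theorem}[\bf Stability for all polynomial times]\label{thmB}
For any $r\in\N$ there are $s\in\N$ and sets $\mathcal G_N\subset\cQ\times\cQ$, with $\mathbb P(\mathcal G_N)\to1$ as $N\to\infty$, such that the following holds. Let $I\in\mathcal G_N$, and let $u$ be a real pair with $\dist_{H^s}(u,\mathfrak T_I)\le N^{-1}$. Then the solution of \eqref{FPU} with $v(0)=\cJ u$ satisfies
$$
\dist_r\big(v(t),\cJ\mathfrak T_I\big)\le N^{-1/2},\qquad\forall\,|t|\le N^r .
$$
In particular $E_n(t)\le C_rN^{-4}\br n^{-2r}$ for all $n$ and all $|t|\le N^r$.
\end{theorem}

\noindent{\bf Comments on Theorems \ref{thmA} and \ref{thmB}}

\smallskip\noindent
$(i)$ {\em Size of the waves.} At specific energy $N^{-4}$, dispersion and nonlinearity balance on the longest waves. The solutions above are therefore not perturbations of motions of the harmonic chain, and the constant in front of $N^{-4}$ is arbitrary.

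\smallskip\noindent
$(ii)$ {\em The sine wave.} Corollary \ref{cor} applies to a standing sine wave of any amplitude. A relatively vanishing change of this datum thus produces a solution which is recurrent forever and never approaches equipartition. Theorem \ref{thmB} is a statement about most tori and makes no claim for a prescribed one.

\smallskip\noindent
$(iii)$ {\em Scope.} The dimension of the tori in Theorem \ref{thmA} is independent of $N$, and we do not claim that they fill a set of positive measure. Chains with fixed ends, the case $\alpha=0$, and the limit $N\to\infty$ at fixed specific energy are not treated.

\medskip\noindent
{\em Notations and terminology.} Constants $C$, and those implicit in $O(\cdot)$, are independent of $N$, which is always taken large. For functions and pairs, $|u|_s:=\sum|n|^s|u_n|\le C\|u\|_{H^{s+1}}$. Operator norms refer to $|\cdot|_0$ unless stated otherwise. Such a norm is the supremum of the norms of the columns. We fix
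\begin{equation}\label{param}
\cc:=24N^2,\qquad\rho:=N^{-3/2},\qquad\e:=N^{-1/5},\qquad K:=N^{1/4}.
\end{equation}
On $\C^\cM$, and by the same formulas on pairs, define
$$
(\mathsf Cv)_m=\overline{v_{-m}},\qquad(\mathsf Rv)_m=v_{-m},\qquad(\mathsf Tv)_m=e^{2\pi\ii m/N}v_m .
$$
A map or a vector field is {\em symmetric} if it commutes with $\mathsf C,\mathsf R,\mathsf T$. A vector field is {\em reversible} if it commutes with $\mathsf C,\mathsf T$ and anticommutes with $\mathsf R$. The pull-back $\Phi^*X:=(d\Phi)^{-1}X\circ\Phi$ of a reversible field by a symmetric map is reversible.

\medskip\noindent
{\em Overview of the proofs.} In the time $\tau$, the KdV approximation has an error $O(N^{-2})$ on smooth states. The derivative lost by the nonlinearity costs only a factor $N$. On a neighborhood of radius $\rho$ of the long waves, with $N^{-2}\ll\rho\ll N^{-1}$, both the error and the quadratic terms are therefore small compared with $\rho$.

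It remains to diagonalize the linearized equation on {\em all} modes, up to a small bounded operator. For $\br m\le K$ we use the differential of $\Psi$. For $\br m>K$ we use a WKB approximation for the lattice. The two families are glued into one chart, in which the chain is a small bounded perturbation of an integrable system (Theorem \ref{NF}). The chart is not symplectic, and reversibility takes over the role of the Hamiltonian structure.

One averaging lemma (Section \ref{sec:step}) then gives both theorems. We iterate it infinitely often for Theorem \ref{thmA} and finitely often for Theorem \ref{thmB}. The measure estimates (Section \ref{sec:measure}) rest on two facts. Only few of the $N$ lattice modes can resonate with a given harmonic of the long wave. Moreover, the coefficients in the expansion of $\omega_n^*$ for large $n$ are linearly independent functions of the actions. The second fact removes the resonances of every order among the cubes $n^3$. Resonances of order four were identified in \cite{KM2} as an obstacle to longer stability times. We prove the independence in Appendix \ref{app} by passing to the soliton limit of the cnoidal wave.

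\medskip\noindent
{\em Related work.} The KdV approximation of \eqref{FPU} on its natural time scale is due to Schneider and Wayne \cite{SW} and, in the periodic case, to Bambusi and Ponno \cite{BP}, who deduced localization of the energy for times $N^3$. Higher order approximations are studied in \cite{GPR}. Using the Toda lattice, Bambusi and Maspero \cite{BM} reached times $N^4$ when $E$ is small; see also \cite{BKP}. KAM tori near the equilibrium were obtained by Rink \cite{R1,R2} and by Henrici and Kappeler \cite{HK}, at energies small in terms of the fixed number $N$. One-gap waves were continued to the lattice by Friesecke and Mikikits-Leitner \cite{FM}, and tori localized in the low modes were investigated formally and numerically in \cite{CEB}. Thermal data are treated in \cite{GMMP}, and \cite{G} is a recent survey. We know of no earlier proof of persistence of multi-solitons in the limit $N\to\infty$, nor of stability of large long waves beyond a fixed power of $N$.

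For perturbations of integrable PDEs we refer to the survey \cite{HuK}, and for stability of the actions near finite gap tori to \cite{BGe,H}. The idea of linearizing the Birkhoff map in the normal directions comes from \cite{K,KM1}. The iteration follows Arnold's scheme \cite{A} in a reversible setting \cite{Sev}. Normalizing only terms with at most two high modes is the strategy of \cite{BaG}. The use of the initial actions to remove resonances goes back to \cite{Bou} and was developed in \cite{BFG,BeG}.

\section{Birkhoff coordinates and the long wave approximation}\label{sec:birkhoff}

We use the following known results on \eqref{KdV}.

\begin{description}
\item[(B1)] For any integer $s\ge0$, $\Psi:H^s\to H^s$ is a real analytic diffeomorphism with $d\Psi(0)={\rm Id}$. It is canonical and transforms \eqref{KdV} as stated above. Moreover $\frac12\int u^2dx=\sum_n2\pi nI_n$, so that $\Psi$ commutes with translations \cite{KP}.
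\item[(B2)] $\Psi$ commutes with the reflection $\mathsf R$ \cite[Addendum to Theorem 1.1]{KM1}.
\item[(B3)] $\Psi-{\rm Id}:H^0\to H^1$ is real analytic \cite{KST}.
\item[(B4)] The map $\omega^*=(\omega_n^*)_{n\ge1}$ is analytic from a complex neighborhood of the positive cone $\ell^2_+$ to $\ell^2$. The operator $d\omega^*(I)+6\,{\rm Id}$ is compact, and it vanishes at $I=0$ \cite[Section 1 and Theorem 1.2(iv)]{KMol}.
\item[(B5)] For finite $S$, the map $\R^S_{>0}\to\R^S$, $I\mapsto(\omega^*_n(I,0))_{n\in S}$, is a local diffeomorphism \cite{BK}.
\end{description}

Introduce the time $\tau:=-t/(24N^3)$. By \eqref{v}, the chain becomes $\partial_\tau v=F(v)$, where
\begin{equation}\label{F}
F(v)_m=\ii k_m\big(-\cc\,v_m+\widehat{G(\varrho)}_m\big),\qquad\varrho_j:=r_j/\mu=\sum_{m\in\cM}v_me^{2\pi\ii mj/N},
\end{equation}
$$
G(\varrho):=-\frac{\cc}{2\mu}\big(V'(\mu\varrho)-\mu\varrho\big)=3\varrho^2+O(N^{-2}\varrho^3).
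$$
The field $F$ is reversible. Since $|\cdot|_0$ is an algebra norm and $|k_m|\le2N$, we have $\|d^2F\|\le CN$ on bounded subsets of $\C^\cM$. Note also that $k_{m+N}=-k_m$ and $4\br m\le|k_m|\le2\pi\br m$.

The limiting field on pairs is
$$
F_\infty(u)^\pm:=\pm\big(-\cc\,\partial_xu^\pm-\partial_x^3u^\pm+6u^\pm\partial_xu^\pm\big).
$$
To remove the coupling between the two waves we use the symmetric map
$$
\cE(u):=\cJ(u+B(u)),\qquad B(u)^\pm:=\frac3\cc\,\partial_x\big(u^\pm\partial_x^{-1}u^\mp\big)+\frac3{2\cc}\Big((u^\mp)^2-\int_0^1(u^\mp)^2dx\Big).
$$

\begin{lemma}\label{consistency}
On any bounded subset of the complexification of $H^6$, the map
$$
\mathcal R(u):=F(\cE(u))-d\cE(u)F_\infty(u)
$$
is holomorphic, and $|\mathcal R(u)|_0\le CN^{-2}$, $|d\mathcal R(u)\phi|_0\le CN^{-2}\|\phi\|_{H^6}$.
\end{lemma}

\begin{proof}
For $|n|<N/2$ we have
\begin{equation}\label{Taylor}
k_n=2\pi n+O(N^{-2}|n|^3),\qquad-\cc k_n=-2\pi\cc n+(2\pi n)^3+O(N^{-2}|n|^5).
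\end{equation}
Moreover $|u|_5\le C$ and $|B(u)|_3\le CN^{-2}$. Truncation and aliasing change the coefficients of $(u^++u^-)^2$ by $O(N^{-5})$ in $|\cdot|_0$. The contributions of $B$ and of $G-3\varrho^2$ to $G(\varrho)$ are $O(N^{-2})$ in $|\cdot|_1$. Hence, with $(Au)^\pm:=\mp\cc\,\partial_xu^\pm$ and $Q(u)^\pm:=\pm3\partial_x\big(2u^+u^-+(u^\mp)^2\big)$,
$$
F(\cE(u))=\cJ\big(F_\infty(u)+AB(u)+Q(u)\big)+O(N^{-2}).
$$
Comparing the coefficients of $u_a^\pm u_b^\mp$ and of $u^\mp_au^\mp_b$ gives $dB(u)[Au]=AB(u)+Q(u)$. Since $dB(u)[F_\infty(u)-Au]=O(N^{-2})$, the first bound follows. The second follows from it by Cauchy's estimate.
\end{proof}

\section{Reformulation of the FPU equations and Normal Form Theorem}

Let $S^\pm\subset\N\cap[1,N^{1/10000}]$, and put
$$
\cS_+:=S^+\cup(N+S^-)\subset\cM,\qquad\cS:=\cS_+\cup(-\cS_+).
$$
We write points of $\C^\cM$ as $\fx=(w,z)$, with $w\in\C^\cS$ and $z\in\C^{\cM\setminus\cS}$, and denote the standard basis by $e_m$. As in the definition of $\cJ$, the indices $n$ and $n+N$ are identified with the $n$th mode of the first and of the second member of a pair. Thus $w$ is a pair of sequences of Birkhoff coordinates, with actions $I=I(w)$. Define
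\begin{equation}\label{freq}
\Omega_m(w):=-\cc k_m+
\begin{cases}
\omega_n^*(I^+),&m=n,\ 0<|n|\le K,\\
-\omega_n^*(I^-),&m=n+N,\ 0<|n|\le K,\\
0,&\br m>K,
\end{cases}
\qquad D(\fx):=\big(\ii\Omega_m(w)\fx_m\big)_{m\in\cM}.
\end{equation}

\begin{theorem}[\bf Normal Form Theorem]\label{NF}
Let $\mathcal C\subset H^{200}$ be a compact set of real pairs, invariant under the rotation of each coordinate. There are $r_0,C>0$ such that for all large $N$ and all $S^\pm$ as above the following holds. Put $\mathcal W:=\{w\in\C^\cS:\dist_{H^{200}}(w,\mathcal C)<r_0\}$. There is a symmetric holomorphic map $\Gamma:\mathcal W\times\{|z|_0<\rho\}\to\C^\cM$, affine in $z$, such that
$$
\Gamma(w,0)=\cE(\Psi(w)),\qquad\|d\Gamma\|+\|(d\Gamma)^{-1}\|\le C,\qquad\Gamma^*F=D+P,\qquad|P|_0\le\rho\e .
$$
\end{theorem}

\begin{proof}
Choose $r_0$ so small that the maps in (B1), for $s\le200$, and in (B3), (B4) are holomorphic and bounded near the $2r_0$-neighborhood of $\mathcal C$, and so is $(d\Psi)^{-1}$ as an operator on $H^0$. Write $u=\Psi(w)$. Let $D_\infty:=\Psi^*F_\infty=(\ii\Omega^\infty_mw_m)_m$. By \eqref{Taylor}, $\Omega_m^\infty-\Omega_m=O(N^{-2}\br m^5)$ for $\br m\le K$. We shall set
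$$
\Gamma(w,z):=\cE(u)+\sum_{m\notin\cS}z_m\phi_m(w),
$$
where the vectors $\phi_m$ are holomorphic and bounded on the $2r_0$-neighborhood and satisfy
\begin{equation}\label{floquet}
\big|dF(\cE(u))\phi_m-d\phi_m[D_\infty]-\ii\Omega_m\phi_m\big|_0\le CN^{-23/100}.
\end{equation}

\smallskip\noindent
{\em Step 1: the modes $\br m\le K$.} Put $\phi_m:=d\cE(u)\,d\Psi(w)e_m$. By (B1) and (B3), it is bounded and equals $\cJ d\Psi(w)e_m+O(N^{-2}K^2)$. Differentiate the identity
\begin{equation}\label{identity}
F\circ\cE\circ\Psi-d(\cE\circ\Psi)D_\infty=\mathcal R\circ\Psi
\end{equation}
in the direction $e_m$. Since $w_{-m}=0$, the actions have derivative zero in this direction. By Lemma \ref{consistency}, the left side of \eqref{floquet} is therefore $O(N^{-2}K^6)=O(N^{-1/2})$.

\smallskip\noindent
{\em Step 2: the modes $\br m>K$.} Let $L:=N^{1/100}$, and let $\Pi_L$ be the projection onto the modes $|n|\le L$. We work with trigonometric polynomials $f(x^+,x^-)$ of degree $O(L)$, measured by the sum of the moduli of their coefficients $f_{a^+,a^-}$. Put
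$$
\cV:=6\,\Pi_Lu^+(x^+)+6\,\Pi_Lu^-(x^-),\qquad[f]_m:=\sum f_{a^+,a^-}\,e_{m+a^++a^-}.
$$
Consider the Fourier multipliers
$$
\mathsf k:=k_{m+a^++a^-},\qquad\mathsf a:=2\pi(a^+-a^-),\qquad\mathsf D:=\cc(\mathsf k-k_m-\mathsf a).
$$
Since $G'(\varrho)_j=\cV(j/N,j/N)+O(N^{-2}+L^{-199})$, formula \eqref{F} gives, for bounded $f$ and $\tilde f=O(N^{-2})$,
$$
dF(\cE(u))\big([f]_m+[\tilde f]_{m+N}\big)=\ii\big[\mathsf k(\cV f-\cc f)\big]_m+\ii\big[\mathsf k(\cc\tilde f-\cV f)\big]_{m+N}+O(N^{-1/2}).
$$
The part of $\mathsf D$ which is linear in $(a^+,a^-)$ is
$$
\mathsf D_0:=2\pi\cc\Big(\big(\cos\tfrac{\pi m}N-1\big)a^++\big(\cos\tfrac{\pi m}N+1\big)a^-\Big).
$$
By Taylor's formula, $\mathsf D-\mathsf D_0=O(\br mL^2)$ and $\mathsf k-k_m=O(L)$. On the modes of $\cV$ exactly one of $a^\pm$ is nonzero. Since $1\pm\cos\frac{\pi m}N\ge2\br m^2/N^2$, we have $|\mathsf D|\ge\br m^2$ on these modes. We may therefore define
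$$
\psi:=\mathsf D^{-1}\mathsf k\cV,\qquad f:=1+\psi+\tfrac12\psi^2,\qquad\tilde f:=\frac{\mathsf k}{\cc(\mathsf k+k_m+\mathsf a)}(\cV f),\qquad\phi_m:=[f]_m+[\tilde f]_{m+N}.
$$
Here $\psi=O(1/\br m)$ and $\tilde f=O(N^{-2})$, so $\phi_m=e_m+O(1/K)$.

Along $F_\infty$, the derivative of $\cV$ is $-\ii\cc\mathsf a\cV+O(1)$. The polynomials $f,\tilde f$ are formed from $\cV$ by products and multipliers. Their derivatives are thus $-\ii\cc\mathsf af+O(1/K)$ and $-\ii\cc\mathsf a\tilde f+O(N^{-2})$. In \eqref{floquet}, the leading terms of the form $[\,\cdot\,]_{m+N}$ cancel by the choice of $\tilde f$. Up to $O(1/K)$, what remains is $\ii[\mathsf k(\cV f)-\mathsf Df]_m$.

Now $\mathsf D1=0$ and $\mathsf D\psi=\mathsf k\cV$. The multiplier $\mathsf D_0$ is a derivation, and $\mathsf D_0\psi=k_m\cV+O(L^2)$. Hence
$$
\mathsf D(\tfrac12\psi^2)=\psi\,\mathsf D_0\psi+O(L^2/\br m)=\mathsf k(\cV\psi)+O(L^2/\br m).
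$$
Finally $\mathsf k(\cV\psi^2)=O(1/\br m)$. As $L^2/K=N^{-23/100}$, this proves \eqref{floquet}.

The vectors $\phi_m$ of this step are polynomials in the Fourier coefficients of $u$. Their coefficients are real, conserve the total index modulo $N$, and do not change when all indices change sign. Together with (B1) and (B2), this shows that $\Gamma$ is symmetric.

\smallskip\noindent
{\em Step 3: invertibility.} By (B3), $d\Psi(w)-{\rm Id}$ and $d\Psi(w)^{-1}-{\rm Id}$ map $H^0$ boundedly to $H^1$, which is compactly embedded in $\ell^1$. So $d\Psi(w)$ is invertible on $\ell^1$, with uniformly bounded inverse. Also $|d\Psi(w)e_n-e_n|_0\to0$ as $|n|\to\infty$. This convergence is uniform, since $w$ ranges in a relatively compact subset of $H^0$.

Replace the columns of $d\Psi(w)$ with $|n|>K$ by $e_n$, and truncate the other columns to the modes of modulus less than $N/2$. This changes the operator by $o(1)$, so its inverse remains uniformly bounded. The new operator preserves the finite dimensional space of pairs supported in $-N/2<n\le N/2$, which is $\C^\cM$, and hence is invertible on it. There it differs from $d\Gamma(w,0)$ by $o(1)$. Finally, $\|\cdot\|_{H^{200}}\le CN^{1/50}|\cdot|_0$ on $\C^\cS$, and thus $\|d\Gamma(w,z)-d\Gamma(w,0)\|\le CN^{1/50}\rho$.

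\smallskip\noindent
{\em Step 4: the remainder.} We use \eqref{identity}, Lemma \ref{consistency}, \eqref{floquet}, the bound on $\Omega_m^\infty-\Omega_m$, and $\|d^2F\|\le CN$. They give
$$
|F\circ\Gamma-d\Gamma\,D|_0\le C\big(N^{-2}+\rho N^{-23/100}+N\rho^2\big)=o(\rho\e).
$$
Applying $(d\Gamma)^{-1}$ completes the proof.
\end{proof}

\section{The normalization step}\label{sec:step}

For $\vartheta\in\C^{\cS_+}$, let $R_\vartheta$ multiply $w_{\pm m}$ by $e^{\pm\ii\vartheta_m}$, $m\in\cS_+$, and leave $z$ fixed. It preserves the actions. A set $\cB\subset\C^\cS$ is called {\em invariant} if it is preserved by $\mathsf C$, $\mathsf R$ and all $R_\vartheta$ with $\vartheta$ real. For $\ell\in\Z^{\cS_+}$, the $\ell$th {\em harmonic} of a function $f$, or of a vector field $P$, is the average over real $\vartheta$ of $e^{-\ii\ell\cdot\vartheta}f\circ R_\vartheta$, respectively of $e^{-\ii\ell\cdot\vartheta}R_\vartheta^*P$. We denote it by $f_\ell$, respectively $P_\ell$. If $f$ is holomorphic on $\cB$, and $R_\vartheta w\in\cB$ whenever $|{\rm Im}\,\vartheta_m|\le\sigma_m$ for all $m$, then
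\begin{equation}\label{decay}
|f_\ell(w)|\le e^{-\sum\sigma_m|\ell_m|}\sup_\cB|f| .
\end{equation}

The {\em low part} of a vector field $P=(P^w,P^z)$ is
$$
P^{\rm lo}:=\big(P^w(w,0),\ P^z(w,0)+\partial_zP^z(w,0)z\big).
$$
Put $\mom(\ell):=\sum_{m\in\cS_+}\br m\ell_m$. If $P$ commutes with $\mathsf T$, only the following entries of $P^{\rm lo}_\ell$ can be nonzero. Congruences are modulo $N$. To each entry we attach a {\em divisor}, writing $\Omega\cdot\ell:=\sum_{m\in\cS_+}\Omega_m\ell_m$.
\begin{equation}\label{divisors}
\begin{array}{lll}
\text{entry}&\text{condition}&\text{divisor}\\ \hline
P^w_\ell(w,0)&\mom(\ell)\equiv0&\Omega\cdot\ell\\
P^z_\ell(w,0)_m&\mom(\ell)\equiv m&\Omega\cdot\ell-\Omega_m\\
\partial_{z_{m'}}P^z_\ell(w,0)_m\qquad&\mom(\ell)+m'\equiv m\qquad&\Omega\cdot\ell+\Omega_{m'}-\Omega_m
\end{array}
\end{equation}
For $\ell=0$, the entries of the first line, and those of the third line with $m=m'$, form the {\em trivial part} $[P]$. From now on, ``divisor'' refers to the nontrivial entries only. Given a finite set $\cL=-\cL\subset\Z^{\cS_+}$ containing $0$, define the projection
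$$
\Pi P:=\sum_{\ell\in\cL}P_\ell^{\rm lo}-[P].
$$

Let $\cB'\subset\cB$ be open invariant sets, bounded in $|\cdot|_0$, such that $\cB$ contains the $\eta$-neighborhood of $\cB'$. Let $0<\eta,\rho_1\le1$. For vector fields we use the norm
$$
\|P\|:=\sup\big\{\max\big(|P^w|_0/\eta,\ |P^z|_0/\rho_1\big):\ w\in\cB,\ |z|_0<\rho_1\big\}.
$$
The supremum of the same expression over $\cB'\times\{|z|_0<\rho_1/2\}$ is denoted by $\|P\|'$.

\begin{lemma}\label{step}
Let $D=(\ii\Omega_m\fx_m)_m$, where the $\Omega_m=-\Omega_{-m}$ are holomorphic functions of $I(w)$, real for real $I$, with uniformly bounded differentials on $\cB$. Let $0<\gamma<1$ and $|\cL|\le\gamma^{-1}$. Assume that all divisors with $\ell\in\cL$ have modulus at least $\gamma$ on $\cB$. Let $P$ be holomorphic and reversible, with $\gamma^{-4}\|P\|$ sufficiently small. Then there is a symmetric field $Y=Y^{\rm lo}$, whose time one map $\Phi$ sends $\cB'\times\{|z|_0<\rho_1/2\}$ into $\cB\times\{|z|_0<\rho_1\}$, such that
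$$
\Phi^*(D+P)=D+P-\Pi P+P',
$$
$$
\|\Pi P\|\le C\gamma^{-1}\|P\|,\qquad\|Y\|\le C\gamma^{-3}\|\Pi P\|,\qquad\|P'\|'\le C\gamma^{-4}\|\Pi P\|\,\|P\| .
$$
The constants depend only on the bounds for $|w|_0$ and $d\Omega_m$.
\end{lemma}

\begin{proof}
By the Schwarz lemma and the description of operator norms by columns, $\|P^{\rm lo}_\ell\|+\|[P]\|\le C\|P\|$. This gives the first bound.

Let $\Delta$ be the operation of multiplying each entry by its divisor. For $Y=\Pi Y$,
$$
[Y,D]:=dD[Y]-dY[D]=-\ii\Delta Y+\mathcal TY,\qquad(\mathcal TY)_m:=\ii\,d\Omega_m[Y^w]\,\fx_m .
$$
The operator $\mathcal T$ is bounded and preserves harmonics. The $w$-component of $\mathcal TY$ is an infinitesimal rotation, and all entries of $\mathcal TY_\ell$ have the divisor $\Omega\cdot\ell$. Hence $\mathcal T\Delta^{-1}\mathcal T=0$. It follows that
$$
Y:=Y_1+(\ii\Delta)^{-1}\mathcal TY_1,\qquad Y_1:=(\ii\Delta)^{-1}\Pi P,
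$$
solves $[Y,D]=-\Pi P$. This field is symmetric. Estimating it column by column, one harmonic at a time, gives $\|Y\|\le C|\cL|\gamma^{-2}\|\Pi P\|$.

Let $\Phi_t$ be the flow of $Y$. Cauchy's estimate gives $\|\Phi_t^*Z-Z\|'\le C\|Y\|\|Z\|$ for $|t|\le1$ and any holomorphic field $Z$. The last bound now follows from
$$
P'=(\Phi_1^*P-P)-\int_0^1(\Phi_t^*\Pi P-\Pi P)\,dt .\qedhere
$$
\end{proof}

\section{Proofs of Theorem \ref{thmA} and Theorem \ref{thmB}}\label{sec:proofs}

Here we prove both theorems except for the measure estimates, which are the subject of Section \ref{sec:measure}.

\subsection{Invariant tori}\label{sec:A}

Apply Theorem \ref{NF}, taking for $\mathcal C$ the set of real $w$ with $I(w)\in\Xi$. Near $\mathcal C$ we use the coordinates $w_{\pm m}=\sqrt{2\pi\br mI_m}\,e^{\pm\ii\theta_m}$, $m\in\cS_+$. Let
$$
\cB(\cO,\kappa,\sigma):=\{w:\ \dist(I,\cO)<\kappa,\ |{\rm Im}\,\theta_m|<\sigma\ \ \forall m\}.
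$$
Fix $\sigma>0$ with $\cB(\Xi,\sigma,2\sigma)\subset\mathcal W$. For $j\ge0$ put
$$
\e_j:=\e^{(6/5)^j},\qquad\gamma_j:=\e_j^{1/20},\qquad\sigma_j:=\sigma(1+2^{-j}),\qquad L_j:=2^j\log^2(1/\e_j),
$$
$$
\eta_j:=\rho\,\gamma_j^2/\gamma_0^2,\qquad\rho_0:=\rho,\qquad\rho_{j+1}:=\e_j^{1/3}\rho_j,\qquad\cL_j:=\{\ell:|\ell|\le L_j\}.
$$
Then $|\cL_j|\le\gamma_j^{-1}$ and $\eta_{j+1}=\e_j^{1/50}\eta_j$.

We construct reversible fields $D_j+P_j$, starting from $D_0+P_0=D+P$, and sets $\cO_j$, starting from $\cO_{-1}=\Xi$. Given $D_j$, let
\begin{equation}\label{Oj}
\cO_j:=\{I\in\cO_{j-1}:\text{ all divisors of $D_j$ with $\ell\in\cL_j$ have modulus}\ge2\gamma_j\text{ at }I\},
\end{equation}
$$
\cB_j:=\cB(\cO_j,\gamma_j^2,\sigma_j),\qquad\cB_j':=\cB(\cO_j,\gamma_j^2/2,\sigma_{j+1}).
$$
The inductive hypothesis has two parts. The frequencies of $D_j$ have gradients bounded on $\cB_j$, independently of $j$. Moreover $\|P_j\|\le\e_j$ in the norm given by $\cB_j,\eta_j,\rho_j$. Both hold for $j=0$.

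Since $L_j\gamma_j^2\ll\gamma_j$ and $\eta_j\ll\gamma_j^2\ll2^{-j}$, Lemma \ref{step} applies and yields a map $\Phi_j$. No coordinate $w_m$ vanishes on $\cB_j$, so $[P_j]=(\ii\,\delta\Omega^{j}_m\fx_m)_m$, where the $\delta\Omega_m^j$ are functions of $I$. By reversibility they are odd in $m$ and real for real $I$. They satisfy
\begin{equation}\label{shift}
|\delta\Omega_m^j|\le C\e_j\ \text{ on }\cB_j,\qquad|\nabla\delta\Omega_m^j|\le C\e_j^{9/10}\ \text{ on }\cB_j',\qquad|\delta\Omega_m^j|\le C\rho\e_j\ \text{ if }m\in\cS .
\end{equation}
We set $D_{j+1}:=D_j+[P_j]$. The new perturbation is
$$
P_{j+1}=(P_j-P_j^{\rm lo})+\sum_{|\ell|>L_j}(P_j^{\rm lo})_\ell+P_j' .
$$
Measure it on $\cB_j'\supset\cB_{j+1}$ with the parameters $\eta_{j+1},\rho_{j+1}$. The first term has $w$-component $O(z)$ and $z$-component $O(z^2)$, so its norm is at most $C\e_j^{1+1/3-1/50}$. The second has norm at most $\e_j^2$ by \eqref{decay}. The third has norm at most $C\e_j^{7/4-1/3}$. The sum is less than $\e_{j+1}$, which closes the induction.

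Define $\Xi_N:=\bigcap_j\cO_j$, and let $I\in\Xi_N$. The maps $\Phi_j$ have the form
$$
\Phi_j(w,z)=\big(w+f_j(w),\ z+A_j(w)z+g_j(w)\big),\qquad|f_j|_0+|g_j|_0+\rho\|A_j\|\le C\rho\,\e_j^{4/5}\ \text{ on }\cB_j'.
$$
Consider the complex torus with actions $I$ and $|{\rm Im}\,\theta_m|\le\sigma/2$. At the points within $O(\eta_j)$ of it, the first two derivatives of $f_j,A_j,g_j$ are $O(\e_j^{3/5})$ by Cauchy's estimate. Hence $\Phi_0\circ\dots\circ\Phi_j$, which is affine in $z$, converges on this torus together with two derivatives. Call the limit $\Phi_\infty$. The frequencies of $D_j$ converge to real numbers $\Omega_m^{\rm lim}$, and $P_j^{\rm lo}\to0$ together with its first derivatives.

We pass to the limit in the conjugacy relation and in its differential at $z=0$. This shows that
$$
U(\theta):=\Gamma\circ\Phi_\infty(w(\theta,I),0)
$$
is an invariant torus of $F$, with frequencies $(\Omega_m^{\rm lim})_{m\in\cS_+}$. It also shows that the variational equation has the form
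$$
\partial_\tau\delta z_m=\ii\Omega_m^{\rm lim}\delta z_m,\qquad\partial_\tau\delta I=T_1(\theta)\delta z,\qquad\partial_\tau\delta\theta=T_2\,\delta I+T_3(\theta)\delta z .
$$
This is the asserted linear stability. For $\ell\ne0$, condition \eqref{Oj} applies to $N\ell$ when $j$ is large, so the frequencies are rationally independent. The formula for $\varpi$ follows from \eqref{freq}, \eqref{shift} and $\tau=-t/(24N^3)$.

Finally, $|U(\theta)-\cJ q(\theta,I)|_0\le C\rho$ on the complex torus. In particular $U$ is an embedding. The difference commutes with $\mathsf T$, so its $\ell$th Fourier coefficient is supported in $m\equiv\mom(\ell)$, where $\br m\le C|\ell|$. Together with \eqref{decay}, this gives \eqref{estA}. \hfill$\square$

\medskip\noindent
{\em Proof of Corollary \ref{cor}.} Let $\epsilon>0$. By (B1) and the compactness of $\mathfrak T_I$ in $H^1$, there are finite sets $S^\pm$ and a box $\Xi$ of positive measure such that all tori with actions in $\Xi$ lie within Hausdorff distance $\epsilon$ of $\mathfrak T_I$ in $H^1$. For large $N$ the set $\Xi_N$ is not empty. Apply \eqref{estA}, and let $\epsilon$ tend to zero sufficiently slowly with $N$. \hfill$\square$

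\subsection{Long time stability}\label{sec:B}

Put $R:=4r+12$, $\gamma:=N^{-1/100}$ and $M:=\lfloor N^\delta\rfloor$. The number $\delta>0$ depends only on $r$. It is less than $10^{-4}$ and $1/(1000R)$, and it will be decreased once more in Proposition \ref{measB}. Apply Theorem \ref{NF} with $S^\pm=\{1,\dots,M\}$, taking for $\mathcal C$ the set of real $w$ with $I(w)\in\cQ\times\cQ$. This set is compact in every $H^s$.

\smallskip\noindent
{\em Step 1: the relevant harmonics.} For $m\in\cS_+$ and $n=\br m$, let
$$
a_m:=\sqrt{2\pi nb_n}+N^{-1/3},\qquad\sigma_m:=\log(1+\kappa a_m^{-1/2}),\qquad\cL:=\Big\{\ell:\sum_m\sigma_m|\ell_m|\le R\log N\Big\}.
$$
Since $\sum\br m^{200}a_m^{1/2}\le C$, we can fix $\kappa>0$, independent of $N$, with the following property. If $|w_{\pm m}|\le a_m$ and $|{\rm Im}\,\vartheta_m|\le\sigma_m$ for all $m$, then $\|R_\vartheta w-R_{{\rm Re}\,\vartheta}w\|_{H^{200}}<r_0/8$.

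The numbers $\sigma_m$ are bounded below, and $\sum_me^{-6\delta\sigma_m}\le C\sum_ma_m^{3\delta}\le C$. Hence $\sum_\ell e^{-6\delta\sum\sigma_m|\ell_m|}\le C$, and
\begin{equation}\label{L}
|\cL|\le CM^{6R}\le\gamma^{-1},\qquad|\ell|_1\le C\log N\ \text{ on }\cL,\qquad\sum_{\ell\notin\cL}e^{-\sum\sigma_m|\ell_m|}\le CN^{-R/2}.
\end{equation}
Formula \eqref{freq} makes sense for all $I\in\cQ\times\cQ$. We define
\begin{equation}\label{GN}
\mathcal G_N:=\{I\in\cQ\times\cQ:\text{ all divisors with $\ell\in\cL$ have modulus}\ge2\gamma\text{ at }I\}.
\end{equation}

\smallskip\noindent
{\em Step 2: normal form.} Fix $I\in\mathcal G_N$. For $0<t\le1$ let
$$
\cB(t):=\{w\in\C^\cS:\ \dist_{H^{200}}(w,\mathcal C)<tr_0,\ \ |I(w)-I|_{\ell^1}<t\gamma^2\}.
$$
The divisors with $\ell\in\cL$ have modulus at least $\gamma$ on $\cB(1)$. We apply Lemma \ref{step} $10R$ times, keeping $D$ and $\eta=\rho$ fixed, and decreasing $t$ from $1$ to $1/2$. By induction, the norm of the perturbation stays below $C\gamma^{-1}\e$. As $\Pi(P-\Pi P)=0$, each step multiplies $\|\Pi P\|$ by at most $C\gamma^{-6}\e\le N^{-1/10}$.

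We obtain a symmetric map $\Phi$ on $\cB(1/2)\times\{|z|_0<2^{-10R}\rho\}$ such that
\begin{equation}\label{final}
\Phi^*(D+P)=D+P_*,\qquad\|P_*\|\le1,\qquad\|\Pi P_*\|\le N^{-R}.
\end{equation}
Composing the time $-1$ maps gives $\Phi^{-1}$ on $\cB(1/3)\times\{|z|_0<2^{-10R-1}\rho\}$. Both maps differ from the identity by $o(\rho)$ and have bounded differentials.

Call a real point $w$ {\em admissible} if $|w_m|$ is within $N^{-1/3}$ of $\sqrt{2\pi\br mI_m}$ for all $m\in\cS_+$. For such points $R_\vartheta w\in\cB(1/4)$ whenever $|{\rm Im}\,\vartheta_m|\le\sigma_m$. Here we used that the actions $I_n^\pm$ with $n>M$ are smaller than any power of $1/N$.

\smallskip\noindent
{\em Step 3: the initial datum.} Let $s'$ be large in terms of $R$ and $\delta$, put $s:=s'+R+1$, and let $u$ be as in the theorem. The map $B$ loses one derivative and carries the factor $N^{-2}$. Iterating $\tilde u\mapsto u-B(\tilde u)$ exactly $R$ times, starting from $u$, we find $\tilde u$ with
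$$
\|\tilde u-u\|_{H^{s'}}\le CN^{-2},\qquad|\cE(\tilde u)-\cJ u|_0\le CN^{-2R}.
$$
Let $\tilde w$ be the truncation of $\Psi^{-1}(\tilde u)$ to $|n|\le M$. It is admissible, bounded in $H^{s'}$, and within $C/N$ of $\Psi^{-1}(\mathfrak T_I)$ in $|\cdot|_0$. Moreover $|\Gamma(\tilde w,0)-\cJ u|_0\le N^{-R}$. Near $(\tilde w,0)$ we have $\|d^2\Gamma\|\le C/\rho$. The inverse function theorem thus gives a real point $\fx_0=(\tilde w,0)+O(N^{-R})$ with $\Gamma(\fx_0)=\cJ u$.

Let $\zeta(w)$ be the $z$-component of $\Phi^{-1}(w,0)$. It commutes with $\mathsf T$, so $\zeta_\ell=0$ unless $\sum\br m|\ell_m|>M$. Such an $\ell$ has either $|\ell|_1\ge\sqrt M$ or a nonzero entry with $\br m\ge\sqrt M$. At the point $\tilde w$ we can use \eqref{decay} with the widths $\log(1+\kappa'\br m^{s'/2})$, where $\kappa'>0$ is a small constant. This gives $|\zeta(\tilde w)|_0\le CM^{-s'/8}\le N^{-R}$. Therefore $(w(0),z(0)):=\Phi^{-1}(\fx_0)$ satisfies
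$$
\dist_0\big(w(0),\Psi^{-1}(\mathfrak T_I)\big)\le CN^{-1},\qquad|z(0)|_0\le CN^{-R}.
$$

\smallskip\noindent
{\em Step 4: the bootstrap.} Let $(w(\tau),z(\tau))$ be the solution of $D+P_*$ with this initial value. At real points neither $D$ nor $[P_*]$ changes the moduli of the coordinates. Indeed, the derivative of $\fx_m\fx_{-m}$ along $[P_*]$ is invariant under the rotation of each coordinate and is odd under $\mathsf R$, while at a real point $\mathsf R\fx$ is such a rotation of $\fx$.

Suppose that $w$ is admissible and $|z|_0\le N^{-r-5}$. We estimate $\Pi P_*$ by \eqref{final}, and the harmonics outside $\cL$ by \eqref{decay} and \eqref{L}. For the $w$-components there is an extra factor $e^{\sigma_m}\le1/\rho$. The field $P_*-P_*^{\rm lo}$ is estimated by the Schwarz lemma. As $R/2=2r+6$, we obtain
$$
\big|\partial_\tau|w_m|^2\big|\le C\big(N^{-2r-6}+|z|_0\big),\qquad\big|\partial_\tau|z|_0\big|\le C\big(N^{-2r-6}+|z|_0^2/\rho\big)\le CN^{-2r-6}.
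$$
By continuity, the solution exists for $|\tau|\le N^r$, and on this interval
$$
|z(\tau)|_0\le CN^{-r-6},\qquad\big||w_m(\tau)|-|w_m(0)|\big|\le CN^{-3}.
$$
The solution of the chain is $v=\Gamma\circ\Phi(w,z)=\cJ\Psi(w)+O(\rho)$. By (B3), $\dist_0(v,\cJ\mathfrak T_I)\le C/N$.

To pass to $|\cdot|_r$, note that $|v-\Gamma\circ\Phi(w,0)|_r\le CN^{-6}$. For a suitable $C'$, the components of $\Gamma\circ\Phi(w,0)$ with $\br m>C'M\log N$ contain only harmonics outside $\cL$. They contribute $O(N^{r-R/2})$ to $|\cdot|_r$. The corresponding components of the points of $\cJ\mathfrak T_I$ are smaller than any power of $1/N$. Hence
$$
\dist_r(v,\cJ\mathfrak T_I)\le C(M\log N)^rN^{-1}\le N^{-1/2}.
$$
The interval $|\tau|\le N^r$ contains $|t|\le N^r$. \hfill$\square$

\section{Measure estimates}\label{sec:measure}

Each $\ell$ has of the order of $N$ divisors, which is too many for a union bound. The curvature of the dispersion relation of the lattice disposes of almost all of them.

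\begin{lemma}\label{count}
Given $C_1$, for any large $N$ and any $\ell$ there is a list of at most $C|\ell|_1$ divisors \eqref{divisors} with the following property. For all real frequencies with $\sup_m|\Omega_m+\cc k_m|\le C_1$, the divisors outside the list have modulus greater than $1$.
\end{lemma}

\begin{proof}
For $\ell=0$ the only divisors are $\Omega_{m+N}-\Omega_m=2\cc k_m+O(1)$, and the list is empty. Let $\ell\ne0$. The first two lines of \eqref{divisors}, and the third with $m=m'$, give at most three divisors. In the remaining case, $b:=m-m'\ne0$ takes at most two values in $\Z/2N\Z$. Up to $O(|\ell|_1)$ and a constant independent of $m'$, the divisor equals
$$
\cc(k_{m'+b}-k_{m'})=4\cc N\sin\frac{\pi b}{2N}\,\cos\frac{\pi(2m'+b)}{2N}.
$$
The factor in front of the cosine has modulus at least $96N^2$. If the divisor has modulus at most $1$, the cosine therefore lies in a fixed interval of length $C|\ell|_1/N^2$. Its argument then lies in two arcs of length $C|\ell|_1^{1/2}/N$. This leaves $C|\ell|_1^{1/2}$ values of $m'$.
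\end{proof}

\begin{proposition}\label{measA}
The sets of Section \ref{sec:A} satisfy $|\Xi\setminus\Xi_N|\to0$.
\end{proposition}

\begin{proof}
By \eqref{shift}, only the divisors listed in Lemma \ref{count} matter. By (B5), we may cover $\Xi$ by finitely many balls on which the tangential frequencies of $D_0$ are bi-Lipschitz coordinates. All frequencies of $D_0$ are uniformly Lipschitz by (B4). The corrections $\sum_{i<j}\delta\Omega^i_m$ have Lipschitz constant $o(1)$ on $\cO_{j-1}$ by \eqref{shift}.

It follows that there is $C_0$ such that any divisor with $|\ell|>C_0$ increases at rate at least $1$ along the direction $\ell$ in these coordinates. At step $j$ it removes a set of measure $O(\gamma_j)$. Altogether these divisors remove at most $C\sum_jL_j^{g+1}\gamma_j=o(1)$.

A divisor with $0<|\ell|\le C_0$ can remove points only at step $0$, since its later corrections are $O(\e)$ and $2\gamma_j\le\gamma_0$ for $j\ge1$. There are boundedly many such divisors. Each is the sum of a constant and a function $f_N$ which, by (B4), is holomorphic and uniformly bounded near a box $[0,A]^g\supset\Xi$. Also by (B4), $|\nabla f_N(0)|=6|\ell|$ in the Euclidean norm. So every limit of a subsequence of $f_N$ is a nonconstant analytic function, and its level sets have measure zero. By compactness, $\sup_t|\{I\in\Xi:|f_N(I)+t|<2\gamma_0\}|\to0$.
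\end{proof}

For Theorem \ref{thmB} we need two elementary facts.

\smallskip\noindent
(F1) {\em Let $f\not\equiv0$ be continuous on $\cQ$ and real analytic in every finite set of variables. Then $f\ne0$ almost everywhere.} Otherwise, by Fubini's theorem, for each $k$ there would be values of $(I_n)_{n>k}$ for which $f$ vanishes identically in $I_1,\dots,I_k$. Uniform continuity would give $f\equiv0$.

\smallskip\noindent
(F2) {\em Let $f$ be a real function on an interval of bounded length, with $|f^{(i)}|\le A$ for $1\le i\le J+1$. If $0<\eta\le\lambda\le A$, then}
$$
\Big|\Big\{|f|\le\eta,\ \max_{1\le i\le J}|f^{(i)}|\ge\lambda\Big\}\Big|\le C_J\,\frac A\lambda\Big(\frac\eta\lambda\Big)^{1/J}.
$$
To see this, cut the interval into pieces of length at most $\lambda/2A$. On any piece meeting the set, one derivative stays above $\lambda/2$ in modulus, and the standard sublevel estimate \cite{Py} applies.

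\begin{proposition}\label{measB}
If $\delta$ is small enough in terms of $r$, the sets \eqref{GN} satisfy $\mathbb P(\mathcal G_N)\to1$.
\end{proposition}

\begin{proof}
Call $n\in\N$ {\em active} if $b_n\ge N^{-1/200}$. For large $N$ all active indices are at most $M$. The least inactive index tends to infinity with $N$. If $\br m\le M$ is inactive, then $\sigma_m\ge\frac1{1400}\log N$. Hence the inactive part of any $\ell\in\cL$ has $\ell^1$-norm at most $1400R$. Put $d:=1400R+2$ and $J:=2d$.

Write $d\omega^*=-6+T$. By (B4) and the compactness of $\cQ$ in $\ell^2$, there is a projection $\Pi_k$ onto finitely many coordinates with $\|(1-\Pi_k)T\|_{\ell^2\to\ell^2}\le1$ on $\cQ$. So $d\omega^*(I)$ is invertible on $\ell^2$ exactly when
$$
\det\big(1+\Pi_kT\,(-6+(1-\Pi_k)T)^{-1}\Pi_k\big)\ne0 .
$$
This determinant equals $1$ at $I=0$. By (F1) it is nonzero almost everywhere, and so is the Wronskian $W_J$ of Proposition \ref{asym}. It therefore suffices to show, for each fixed $A_0$, that the complement of $\mathcal G_N$ has probability $o(1)$ within the event
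$$
\|d\omega^*(I^\pm)^{-1}\|_{\ell^2\to\ell^2}\le A_0,\qquad|W_J(I^\pm)|\ge1/A_0 .
$$

Consider a divisor with $0\ne\ell\in\cL$. Choose one of the two waves on which $\ell$ does not vanish, call its actions $I$, and freeze the actions of the other. Up to a sign and an additive constant, the divisor is
$$
f(I)=\sum_{n\ge1}\nu_n\omega_n^*(I),\qquad\nu_n\in\Z .
$$
Here $\nu$ agrees with $\ell$ for $n\le M$, and its part with $n>M$ has $\ell^1$-norm at most two. Split $\nu=\nu'+\nu''$ into its active and inactive parts. Then $|\nu''|_1\le d$.

\smallskip\noindent
{\em Case 1: $\nu'\ne0$.} By compactness, the blocks of $T$ between active and inactive indices have norm $o(1)$, uniformly on $\cQ$. So the active part of $\nabla f$ has $\ell^2$-norm at least $1/(2A_0)$, and $|\partial_{I_n}f|\ge1/M$ for some active $n$. The first two derivatives of $f$ are $O(\log N)$. We apply (F2) with exponent $1$ in each active variable, whose density is at most $N^{1/200}$. The probability that $|f+{\rm const}|<2\gamma$ is then at most $CM^4N^{1/200}\gamma=CM^4N^{-1/200}$.

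\smallskip\noindent
{\em Case 2: $\nu'=0$.} Let $n_0\le M$ be the least index with $\nu_{n_0}\ne0$, and put $\mu_j:=\sum_n\nu_nn^{-2j-1}$. Let $p(y)$ be the product of the factors $y-n^{-2}$ over the other indices in the support of $\nu$. It has degree less than $d$ and bounded coefficients. Since $|n_0^{-2}-n^{-2}|\ge\frac12n_0^{-3}$ for $n>n_0$,
$$
\Big|\sum_n\nu_nn^{-3}p(n^{-2})\Big|=|\nu_{n_0}|\,n_0^{-3}\,|p(n_0^{-2})|\ge2^{-d}n_0^{-3d}.
$$
Hence $\max_{1\le j\le d}|\mu_j|\ge n_0^{-3d}/C$. Proposition \ref{asym} gives
$$
\partial_{I_1}^if=\sum_{j=1}^J\mu_j\,\partial_{I_1}^i\beta_j+O(n_0^{-4d-3}),\qquad1\le i\le J .
$$
The matrix $(\partial_{I_1}^i\beta_j)$ has a bounded inverse on our event, and $n_0\to\infty$. Thus $\max_{1\le i\le J}|\partial_{I_1}^if|\ge M^{-3d}/C$. By (F2) in the variable $I_1$, the probability that $|f+{\rm const}|<2\gamma$ is at most $CM^{6d}\gamma^{1/J}$.

\smallskip
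By Lemma \ref{count} and \eqref{L}, at most $CM^{6R}\log N$ divisors matter. Their total contribution is at most
$$
CM^{6R+6d+1}\big(N^{-1/200}+N^{-1/(200d)}\big).
$$
Since $d$ does not depend on $\delta$, this tends to zero if $\delta$ is small.
\end{proof}

This completes the proofs of Theorems \ref{thmA} and \ref{thmB}.

\appendix

\section{Asymptotics of the KdV frequencies}\label{app}

\begin{proposition}\label{asym}
There are functions $\beta_j$, $j\ge1$, on $\cQ$ with the following properties.

\noindent$(i)$ The $\beta_j$ and their derivatives in $I_1$ are continuous, and real analytic in every finite set of variables.

\noindent$(ii)$ For all $i\ge0$ and $J\ge1$, uniformly on $\cQ$,
$$
\partial_{I_1}^i\Big(\omega_n^*-\sum_{j=1}^J\beta_j\,n^{-2j-1}\Big)=O(n^{-2J-3}).
$$
$(iii)$ For every $J$, the function $W_J:=\det(\partial_{I_1}^i\beta_j)_{1\le i,j\le J}$ does not vanish identically.
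\end{proposition}

We use the classical description of the frequencies of finite gap potentials \cite{DKN,K}. Let $\Lambda_0<\dots<\Lambda_{2h}$ be the band edges of $-\partial_x^2+u$, where $u$ has $h$ open gaps, and let $X(\lambda):=\prod_i(\lambda-\Lambda_i)$. On $\C\setminus[\Lambda_0,\infty)$, the quasimomentum and the quasienergy are
$$
\mathsf p=\int_{\Lambda_0}^\lambda\frac{P_1\,d\lambda}{2\sqrt X},\qquad\mathsf e=\int_{\Lambda_0}^\lambda\frac{12P_3\,d\lambda}{\sqrt X}.
$$
The real monic polynomials $P_1,P_3$, of degrees $h$ and $h+1$, are determined by two requirements. Both differentials have integral zero over each gap, and $\mathsf e=8\lambda^{3/2}+O(\lambda^{-1/2})$. Since $u$ has mean zero, $\mathsf p=\lambda^{1/2}+O(\lambda^{-3/2})$. At the endpoints of the $n$th gap, whether open or collapsed, the boundary values from above are
\begin{equation}\label{classical}
\mathsf p=\pi n,\qquad\mathsf e=(2\pi n)^3+\omega_n^* .
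\end{equation}

\begin{proof}[Proof of Proposition \ref{asym}]
{\em Step 1: finite gap potentials.} For $I\in\cQ$ let $I^{(k)}:=(I_1,\dots,I_k,0,\dots)$. The corresponding potentials are bounded in $H^1$, uniformly in $I$ and $k$. So $\Lambda_0$ and the sum of the gap lengths are bounded, and all edges are $O(k^2)$ \cite{KP}.

Both $P_1$ and $P_3$ have a zero in each gap. The zeros of $P_3$ add up to $\frac12\sum\Lambda_i$, so its remaining zero is bounded. With $y=\sqrt\lambda$ it follows that
$$
d\mathsf p/dy=1+O(y^{-2}),\qquad d\mathsf e/dy=24y^2+O(1)\qquad(|y|\ge Ck),
$$
with constants independent of $k$. Both $\mathsf p$ and $\mathsf e$ are odd in $y$ there. Thus $\mathsf e-8\mathsf p^3$ is an odd holomorphic function of $\mathsf p$ for $|\mathsf p|\ge C'k$. It is bounded by $C|\mathsf p|$ and vanishes at infinity.

Its Laurent series has no term $\mathsf p^{-1}$, because the integral of $\mathsf e\,d\mathsf p$ over a large circle in the $\lambda$-plane is zero. Indeed, this form is continuous across the bands, and across each gap its jump is a constant multiple of $d\mathsf p$. By \eqref{classical} and Cauchy's estimate,
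\begin{equation}\label{Laurent}
\omega_n^*(I^{(k)})=\sum_{j\ge1}\beta_j^{(k)}n^{-2j-1}\quad(n\ge Ck),\qquad|\beta_j^{(k)}|\le(Ck)^{2j+2}.
\end{equation}

\smallskip\noindent
{\em Step 2: the limit $k\to\infty$.} By (B4), $\omega_n^*(I)-\omega_n^*(I^{(k)})=O(k^{-\infty})$ uniformly in $n$. Here $O(k^{-\infty})$ means smaller than any power of $1/k$. Fix $J$, truncate \eqref{Laurent} after $J$ terms, and evaluate at $n=k^2,2k^2,\dots,Jk^2$. Solving the resulting Vandermonde system, we find constants $t_{ji}$ such that
$$
f_{j,k}(I):=k^{4j+2}\sum_{i=1}^Jt_{ji}\,\omega^*_{ik^2}(I)=\beta_j^{(k)}+O(k^{4j-2J}),\qquad1\le j\le J .
$$
The same holds with $\beta_j^{(k+1)}$ on the right. As $J$ is arbitrary, $\beta_j^{(k)}=\beta_j+O(k^{-\infty})$ for certain continuous functions $\beta_j$. Taking $k=\lfloor\sqrt n\rfloor$ in \eqref{Laurent} gives $(ii)$ for $i=0$ with remainder $O(n^{-J-1})$. Since $J$ is arbitrary, the remainder is in fact $O(n^{-2J-3})$.

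Now fix $k_0$ and regard $I_1,\dots,I_{k_0}$ as complex variables. The two constants theorem, applied in each variable, gives the following. A holomorphic function bounded by $A$ on a fixed complex neighborhood of the box, and by $\epsilon\le A$ on the box, is bounded by $\epsilon^\vartheta A^{1-\vartheta}$ on a smaller neighborhood, where $\vartheta>0$ depends only on the neighborhoods.

By (B4), the differences $f_{j,k+1}-f_{j,k}$ are $O(k^{4j+2})$ on the complex neighborhood. On the box they are $O(k^{4j-2J})$. For $J$ large they are therefore summable on the smaller neighborhood, uniformly in the other variables. This proves $(i)$. The same interpolation, applied to the remainders in $(ii)$ with a larger $J$, extends their bounds to complex $I_1$. Cauchy's estimate then gives $(ii)$ for all $i$.

\smallskip\noindent
{\em Step 3: independence.} We restrict to $I=(I_1,0,0,\dots)$. There the $\beta_j$ are the Laurent coefficients in \eqref{Laurent} for a one-gap potential, and they are analytic in $I_1\in(0,\infty)$. By the Wronskian criterion for analytic functions, it suffices to show that $1,\beta_1,\dots,\beta_J$ are linearly independent on this half line.

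With $\Sigma:=\Lambda_0+\Lambda_1+\Lambda_2$, the normalizations give
$$
P_1=\lambda-\Sigma/2,\qquad\mathsf e=8\sqrt X+4\Sigma\,\mathsf p .
$$
Expanding at infinity shows that each $\beta_j$ is a polynomial in $\Lambda_0,\Lambda_1,\Lambda_2$.

Let $\mathbf K,\mathbf E$ be the complete elliptic integrals with parameter $m\in(0,1)$, and put $\kappa:=2\mathbf K$. The cnoidal wave $2m\kappa^2\,{\rm sn}^2(\kappa x\,|\,m)-2\kappa^2+4\kappa\mathbf E$ has period one and mean zero. Only its first gap is open, and its edges are
$$
4\kappa\mathbf E-(2-m)\kappa^2,\qquad4\kappa\mathbf E-\kappa^2,\qquad4\kappa\mathbf E-(1-m)\kappa^2 .
$$
As $\kappa\to\infty$, both $1-m$ and $\mathbf E-1$ are exponentially small. Hence $\beta_j=\widehat\beta_j(\kappa)+o(1)$, where the polynomial $\widehat\beta_j$ is obtained by substituting $\Lambda_0=\Lambda_1=4\kappa-\kappa^2$ and $\Lambda_2=4\kappa$. A linear relation among $1,\beta_1,\dots,\beta_J$ thus implies the same relation among $1,\widehat\beta_1,\dots,\widehat\beta_J$.

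For these degenerate edges, put $\lambda=4\kappa+k^2$. Then
$$
\mathsf p=k+2\arctan(\kappa/k),\qquad\mathsf e=8k(k^2+\kappa^2)+(48\kappa-8\kappa^2)\,\mathsf p .
$$
The ratio $y:=k/\mathsf p$ is an analytic function of $\zeta:=\kappa/\mathsf p^2$ and $\chi:=\kappa^2/\mathsf p^2$ near the origin, and
$$
\mathsf e/\mathsf p^3=8y^3+8\chi(y-1)+48\zeta .
$$
The coefficient of $\mathsf p^{-2j-4}$ in this expression is $\pi^{2j+1}\widehat\beta_j$. It is homogeneous of degree $j+2$ in $(\kappa,\kappa^2)$. So it is divisible by $\kappa^{j+2}$, and the coefficient of $\kappa^{j+2}$ is found by setting $\chi=0$. In that case $y(1-y)=2\zeta$, and
$$
\mathsf e/\mathsf p^3=8-8(1-y)^3=8-\big(1-\sqrt{1-8\zeta}\big)^3 .
$$
All Taylor coefficients of order at least three of this function are strictly negative. Therefore $\widehat\beta_j$ vanishes at $\kappa=0$ to order exactly $j+2$. The polynomials $1,\widehat\beta_1,\dots,\widehat\beta_J$ have distinct orders of vanishing, so they are linearly independent.
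\end{proof}

\end{document}
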